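\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\vpi}{\varpi}
\newcommand{\gln}{\mathrm{GL}_n}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
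\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{assG}{Assumption G}
\newtheorem*{assL}{Assumption L}
\numberwithin{equation}{section}

\title[Trianguline lifts with arbitrary residual image]{Trianguline lifts of global mod $p$ Galois representations with arbitrary image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every prime $p$ and every number field $F$, each odd $n$-dimensional mod $p$ Galois representation of $F$ has a finitely ramified lift to characteristic zero which is regular trianguline above $p$. Nothing is assumed about the image, and for $p=2$ nothing is assumed at all. This confirms an expectation of Fakhruddin, Khare and Patrikis. We also give a numerical condition under which the lift can be made crystalline up to twist at a given set of places above $p$, and a version for other reductive groups.
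\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with absolute Galois group $\Gamma_F$, let $k$ be a finite field of characteristic $p$, and let $\br:\Gamma_F\to\gln(k)$ be a continuous representation, with $n\ge2$. The geometric lifting theorems of \cite{FKP1} and \cite{FKP2} do not apply to $\br$ if $n>2$ or if $F$ has a complex place. In \cite{FKP3}, Fakhruddin, Khare and Patrikis looked instead for lifts which are finitely ramified and trianguline above $p$, the properties expected of representations attached to points of eigenvarieties. For $p\neq2$ their parity condition is the following one.

\begin{defn}
An $n$-dimensional representation of $\Gamma_F$ over a field of characteristic different from $2$ is \emph{$\gln$-odd} if, for each complex conjugation, the multiplicities of the eigenvalues $1$ and $-1$ differ by at most one. In characteristic $2$ we regard every representation as $\gln$-odd.
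\end{defn}

By \cite[Theorem 1.2]{FKP3}, a $\gln$-odd $\br$ has such a lift if $p$ is large in terms of $n$ and $F$ and $\br|_{\Gamma_{F(\mu_p)}}$ is absolutely irreducible. In \cite[Theorem 3.8]{FKP3} irreducibility is relaxed to a list of conditions on the adjoint representation. There $p$ must still be large, and the conditions exclude, for instance, every $\br$ when $\mu_p\subset F$. The authors express the expectation \cite[Remark 3.9]{FKP3} that oddness alone should suffice. We prove that it does.

\begin{thm}\label{t:main}
Let $F$ be any number field, $p$ any prime, and $\br:\Gamma_F\to\gln(k)$ any $\gln$-odd representation. There is a finite extension of $W(k)[1/p]$, with ring of integers $\co$ and uniformiser $\vpi$, and a $\gln$-odd lift $\rho:\Gamma_F\to\gln(\co)$ of $\br$ which is ramified at only finitely many places and is regular trianguline at every place above $p$. The image of $\rho$ contains the kernel of $\mathrm{SL}_n(\co)\to\mathrm{SL}_n(\co/\vpi)$.
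\end{thm}

This follows from Theorem \ref{t:gln}, which is stronger in two ways. Let $F$ have $r_1$ real and $r_2$ complex places, and for $p\ne2$ and $v$ real let $a_v$ be the difference of the two multiplicities above. First, oddness can be weakened to
\begin{equation}\label{e:weak}
\sum_{v\ \mathrm{real}}a_v^2\le nr_1+2(n-1)r_2 ,
\end{equation}
which says that the expected dimension of the space of trianguline deformations with fixed determinant is non-negative. Second, any surplus in \eqref{e:weak} can be used to make the lift crystalline up to twist at some of the places above $p$. For example, if $F$ is imaginary quadratic and $p$ splits in $F$, then every $\br$ has a finitely ramified lift which is crystalline at one place above $p$ and trianguline at the other (Corollary \ref{c:cm}).

The closest earlier result is the recent theorem of Luo \cite[Theorem 1.1]{Luo} that every $\br$ has a finitely ramified lift. That theorem imposes no condition at the places above $p$. Like Luo, we allow a highly ramified coefficient ring. Some enlargement is unavoidable for arbitrary $\br$, since Scavia \cite{Sca} has found representations of $\Gamma_\Q$ over $\F_p$ with no lift to $\Z/p^2$.

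For other reductive groups $G$ there is a trianguline lifting theorem in \cite[Theorem 3.16]{FKP3}, from which Conti, Moakher and Quast \cite{CMQ} have removed a restriction on the Dynkin type. When the derived group is almost simple, our Theorem \ref{t:G} removes the hypotheses on the image of $\br$, and replaces $p\gg_G0$ by an explicit condition which holds for all $p$ if $G$ is $\mathrm{GSp}_{2n}$, $\mathrm{G}_2$, $\mathrm{F}_4$ or $\mathrm{E}_8$. In that theorem the existence of local lifts remains a hypothesis.

\subsection{}
These results come from a general local--global theorem, Theorem \ref{t:general}, which is proved in three stages. In \S\ref{s:charp} we deform $\br$ in characteristic $p$, to high order and with large image, by Shafarevich's shrinking method \cite{SW}. In \S\ref{s:infinite} we regard the result as a representation over $\co/\vpi^C$ and lift it to $\co$, allowing infinitely many ramified primes, by a form of the doubling method of \cite{SW} and \cite{KLR}. In \S\ref{s:general} we return to a finite ramification set, by a variant of the relative deformation theory of \cite{FKP1}.

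This is also the plan of Luo's proof \cite[\S1.2]{Luo}, and we claim no novelty for it. In particular, shrinking the coefficient ring, using primes with diagonal inertia to control classes inflated from the image, and decreasing the length of a Selmer group one prime at a time all appear there. However, Luo works over rings $W(k')[\zeta]$, with $\zeta$ a root of unity of $p$-power order, and constructs special local lifts over these rings. The trianguline and crystalline lifts that we use are defined over a field $E_0$ over which we have no control. The main additional ingredient is Proposition \ref{p:rigid}, a bound for cocycles on congruence subgroups over $E_0(\zeta)$ which is uniform in $\zeta$, for any $E_0$ and any Dynkin type. It rests on Tate's estimate for differents in the cyclotomic tower. With it we can prescribe arbitrary analytic families of local lifts, which play the part of the $p$-adic manifolds of \cite[\S2]{FKP3}. We give the global argument in full and do not use the results of \cite{Luo}.

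\section{Cocycle constructions}

All homomorphisms and cochains are continuous. We write $\Gamma_v$ for a decomposition group at a place $v$, $\chi$ for the $p$-adic cyclotomic character and $\bar\chi$ for its reduction. The letters $\cS$ and $\cT$ denote finite sets of places of $F$ containing those above $p$ and $\infty$, and $\Gamma_{F,\cT}$ is the largest quotient of $\Gamma_F$ unramified outside $\cT$. For a finite $p$-primary Galois module $M$ we put $M^*=\Hom(M,\mu_{p^\infty})$, and $\langle\ ,\ \rangle_v$ is the local duality pairing.

Fix a primitive $p$-th root of unity $\omega\in\overline F$. For a prime $u\nmid p$ of a number field, $\sigma_u\in\Gamma_u$ is a lift of arithmetic Frobenius, and $\tau_u$ is a lift of a generator of tame inertia which multiplies the $p$-th roots of a uniformiser by $\omega$. At an auxiliary prime, $\Gamma_u$, $\sigma_u$ and $\tau_u$ are chosen when the prime is introduced. If $M$ and $\psi\in H^1(\Gamma_u,M^*)$ are unramified, then $\langle z,\psi\rangle_u$ is $\psi(\sigma_u)(z(\tau_u))$, up to a universal sign, when $\tau_u$ is used to identify $\mu_{p^\infty}$ with $\Q_p/\Z_p$.

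\subsection{Global cocycles with prescribed local behaviour}\label{s:embed}

Let $\cE$ be a finite group, $M$ an abelian normal $p$-subgroup, and $\rho:\Gamma_{F,\cT}\to\cE/M$ a homomorphism. Suppose that for every place $v$ we have a lift $\lambda_v:\Gamma_v\to\cE$ of $\rho|_{\Gamma_v}$, unramified for almost all $v$. The following is a standard form of Poitou--Tate duality.

\begin{lem}\label{l:obs}
These data determine a homomorphism $o:H^1(\Gamma_F,M^*)\to\Q/\Z$, functorial in $(\cE,M)$, with the following properties.
\begin{enumerate}
\item Multiplying the $\lambda_v$ by cocycles $z_v\in Z^1(\Gamma_v,M)$, almost all unramified, adds $\sum_v\langle z_v,\cdot\rangle_v$ to $o$.
\item If $o$ vanishes on $H^1(\Gamma_{F,\cT},M^*)$, then $\rho$ has a lift $\rho':\Gamma_F\to\cE$ with $\rho'|_{\Gamma_v}=z_v\lambda_v$, where $z_v$ is a coboundary for $v\in\cT$ and an unramified cocycle for $v\notin\cT$.
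\end{enumerate}
\end{lem}

\begin{proof}
Lift $\rho$ to a continuous map $\tilde\rho:\Gamma_F\to\cE$. Write $\tilde\rho(g)\tilde\rho(h)=c(g,h)\tilde\rho(gh)$ and $\lambda_v=b_v\tilde\rho$, so that $db_v=-c$. Since $H^3(\Gamma_F,\overline F{}^\times)=0$, for a cocycle $\psi$ we may write $c\cup\psi=d\epsilon$. Put $o(\psi)=\sum_v\operatorname{inv}_v(b_v\cup\psi+\epsilon)$. By the reciprocity law this is independent of the choices. Functoriality and (1) are clear.

On everywhere locally trivial classes, $o$ is, up to sign, the Poitou--Tate pairing with the everywhere locally trivial class of $c$ \cite[I, \S4]{Mil}. In (2) this class is therefore zero, and we may take $\tilde\rho$ to be a homomorphism and $\epsilon=0$. The annihilator of the compact group $\prod_{v\notin\cT}H^1_{\mathrm{ur}}(\Gamma_v,M)$ in $H^1(\Gamma_F,M^*)$ is $H^1(\Gamma_{F,\cT},M^*)$. After adding unramified classes outside $\cT$ we may thus assume that $(b_v)_v$ annihilates $H^1(\Gamma_F,M^*)$. It then comes from a global cocycle $h$, and we take $\rho'=h\tilde\rho$.
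\end{proof}

We call $o$ the \emph{obstruction}. When lifts are specified only at $\cT$ we use unramified lifts elsewhere. By (1), their choice does not affect $o$ on $H^1(\Gamma_{F,\cT},M^*)$.

For a number field $K\ni\omega$, let $(\ ,\ )_w$ be the antisymmetric $\F_p$-valued Hilbert pairing on $\Hom(\Gamma_w,\F_p)$. We normalise it so that $(a,b)_w=a(\sigma_w)b(\tau_w)$ if $w\nmid p\infty$ and $a$ is unramified. The next lemma and its proof are adapted from \cite[Theorem 13]{SW}.

\begin{lem}\label{l:double}
Let $K\subset L$ be finite Galois extensions of $F$, unramified outside $\cT$, with $\omega\in K$. Let $g$ be a $p$-th power in $\Gal(L/K)$. For each place $w$ of $K$ above $\cT$ let $y_w\in\Hom(\Gamma_w,\F_p)$ be unramified, and zero unless $w\nmid p\infty$ and the prime of $F$ below $w$ splits completely in $K$. Assume that $\sum_w(y_w,b)_w=0$ for all $b\in\Hom(\Gal(L/K),\F_p)$.

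Then there is an $a\in\Hom(\Gamma_K,\F_p)$ with components $y_w$ above $\cT$ which is ramified at some prime, and such that every prime $w$ at which $a$ ramifies has the following properties.
\begin{enumerate}
\item The prime of $F$ below $w$ is not in $\cT$ and splits completely in $K$.
\item $a(\tau_w)=1$, and $\sigma_w$ can be chosen to map to $g$ and to satisfy $a(\sigma_w)=0$.
\item $a$ vanishes on $\Gamma_{\gamma w}$ for $1\ne\gamma\in\Gal(K/F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y'_w=y_w/2$ if $p\ne2$ and $y'_w=y_w$ if $p=2$. We construct primes $w_1,w_2,\dots$ as in (1), with Frobenius $g$ and lying above distinct primes of $F$, and characters $a_i$ which are ramified only at $w_i$, have $a_i(\tau_{w_i})=1$, and have components $y'_w$ above $\cT$. Define functions on $\Gal(K/F)\smallsetminus\{1\}$ by $l_{ij}(\gamma)=a_i(\sigma_{\gamma w_j})$.

When constructing $a_j$ we may prescribe the $l_{ji}$ for $i<j$ at will. Indeed, let $\cT'$ consist of $\cT$ and the primes below $w_1,\dots,w_{j-1}$, and choose any unramified $y'_w$ above $\cT'\smallsetminus\cT$. The functional $b\mapsto\sum_w(y'_w,b)_w$ is an element $\theta$ of $\Gal(K'/K)$, where $K'$ is the maximal elementary abelian $p$-extension of $K$ unramified outside $\cT'$. Both $\theta$ and $g$ are trivial on $K'\cap L$. So there is a prime $w_j$ of degree one, not above $\cT'$, with Frobenius $(\theta,g)$ in $K'L$. Poitou--Tate duality then gives $a_j$.

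Put $l^\dagger(\gamma)=\bar\chi(\gamma)l(\gamma^{-1})$. The conjugate of $a_j$ by $\gamma\neq1$ is ramified only at $\gamma w_j$, and takes the value $\bar\chi(\gamma)^{-1}$ on $\tau_{\gamma w_j}$. Its pairing with $a_i$ is zero away from $w_i$ and $\gamma w_j$. The product formula therefore gives
\[
l_{ij}=l_{ji}^\dagger\qquad\text{for all }i,j,\text{ including }i=j.
\]

If $p\ne2$, prescribe $l_{ji}=-l_{ii}$ for all $i<j$. There are $i<j$ with $l_{ii}=l_{jj}$, and then also $l_{ij}=-l_{jj}$. We take $a=a_i+a_j$.

Let $p=2$. We claim that $l_{ii}(\gamma)=0$ if $\gamma$ has order $2$. Induce the character $(-1)^{a_i}$ to a two-dimensional real representation $V$ of the absolute Galois group of $K^\gamma$, and consider its second Stiefel--Whitney class in the Brauer group of $K^\gamma$. At the place below $w_i$ its invariant is $l_{ii}(\gamma)/2$. At every other place the invariant is zero, because either the place is finite and $V$ is unramified, or $V$ is locally the sum of a character and the trivial character. The claim follows.

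Hence $l_{ii}=f_i+f_i^\dagger$ for a function $f_i$, which we choose to depend only on $l_{ii}$. When constructing $a_j$, prescribe $l_{ji}=f_i$ if $i$ is the largest index below $j$ with its value of $l_{ii}$, and $l_{ji}=f_i^\dagger$ otherwise. Stop when some value has occurred three times, at $i<j<m$, and put $f=f_i$. Then $l_{ji}=l_{mj}=f$ and $l_{mi}=f^\dagger$. On the conjugates of each of $w_i,w_j,w_m$, the character $a=a_i+a_j+a_m$ is given by $l_{ii}+f+f^\dagger=0$.

In both cases we obtain $a(\sigma_w)=0$ by multiplying $\sigma_w$ by a power of $\tau_w$.
\end{proof}

For the rest of this subsection assume that $pM=0$, and that $\cE/M$ has a character which pulls back to $\bar\chi$ under all the homomorphisms considered. Let $\cE_1\subset\cE$ be its kernel, and let $\cE_0$ be the centraliser of $M$ in $\cE_1$. Fix a set $\cX\subset\cE_0\times M$ which is \emph{ample}, meaning that its first coordinates are $p$-th powers in $\cE_0$ and its second coordinates span $M$. A homomorphism $\rho:\Gamma_F\to\cE$ is \emph{of type $\cX$} at $u$ if it is tame there and $(\rho(\sigma_u),\rho(\tau_u))\in\cX$.

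\begin{prop}\label{p:first}
Let $\rho:\Gamma_{F,\cT}\to\cE/M$ be surjective, with local lifts $\lambda_v$ for $v\in\cT$. Suppose that the obstruction vanishes on $H^1(\cE/M,M^*)$. Then there are a finite set of primes $\cQ$ disjoint from $\cT$ and a surjective lift $\rho':\Gamma_{F,\cT\cup\cQ}\to\cE$ which is $M$-conjugate to $\lambda_v$ at each $v\in\cT$, such that for $u\in\cQ$
\[
\rho'(\tau_u)=X_u,\quad\rho'(\sigma_u)=Y_ug_u,\qquad\text{with }(g_u,X_u)\in\cX,\ Y_u\in M.
\]
\end{prop}

\begin{proof}
For $(g,X)\in\cX$ and $\gamma\in\Gamma_F$ with $\rho(\gamma)=gM$, consider the functional $\psi\mapsto\psi(\gamma)(X)$ on the finite group $H^1(\Gamma_{F,\cT},M^*)$. A class killed by all of these vanishes on $\ker\rho$, so it is killed by $o$. Hence the restriction of $o$ lies in their span.

By Chebotarev's theorem, each of these functionals is obtained with $\gamma=\sigma_u$ for infinitely many $u$. At such a prime we may replace the unramified lift $\sigma_u\mapsto g$ by the lift $\sigma_u\mapsto g$, $\tau_u\mapsto X$. Up to a fixed sign, this adds the functional to $o$. By doing so at finitely many distinct primes we make $o$ vanish on $H^1(\Gamma_{F,\cT},M^*)$. Using a functional $p$ more times changes nothing, so we can arrange that the $X_u$ span $M$. Now apply Lemma \ref{l:obs}(2).
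\end{proof}

The errors $Y_u$ will be removed by the next result.

\begin{prop}\label{p:second}
Let $\cQ$ be a finite set of primes disjoint from $\cT$. Let $\rho:\Gamma_{F,\cT\cup\cQ}\to\cE$ be surjective and tame at each $u\in\cQ$, with $\rho(\sigma_u)\in\cE_0$ and $X_u=\rho(\tau_u)\in M$. Let $Y_u\in M$ satisfy
\[
\sum_{u\in\cQ}X_u\otimes Y_u=0\quad\text{in the coinvariants }(M\otimes_{\F_p}M)_{\cE_1}.
\]
Then there is a cocycle $h\in Z^1(\Gamma_F,M)$ which is a coboundary at each $v\in\cT$ and has $h(\tau_u)=0$ and $h(\sigma_u)=-Y_u$ for $u\in\cQ$, such that $h\rho$ is surjective and is of type $\cX$ at all its ramified primes outside $\cT\cup\cQ$.
\end{prop}

\begin{proof}
Let $K$ be the fixed field of $\rho^{-1}(\cE_0)$, and put $H=\cE_1/\cE_0=\Gal(K/F(\omega))$. Each $u\in\cQ$ splits completely in $K$. Let $w_u$ be the prime above it determined by $\Gamma_u$. Let $R$ be the kernel of the map
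\begin{equation}\label{e:pres}
\F_p[H]^{\cQ}\longrightarrow M,\qquad(c_u)\longmapsto\textstyle\sum_uc_uX_u,
\end{equation}
and let $\iota$ be the anti-involution $\gamma\mapsto\gamma^{-1}$ of $\F_p[H]$.

We describe a modification of $\rho$ attached to $(c_u)\in R$ and $(g,X)\in\cX$. Let $L$ be the fixed field of $\ker\rho$, and write $c_u=\sum_\gamma c_{u,\gamma}\gamma$. For $\gamma\in H$ let $y_{\gamma w_u}$ be the unramified character with value $c_{u,\gamma}$ on Frobenius, and let $y_w=0$ at the other places above $\cT\cup\cQ$. Since $H$ fixes $\omega$, every $b\in\Hom(\cE_0,\F_p)$ satisfies $\sum_w(y_w,b)_w=b(\sum_uc_uX_u)=0$. So Lemma \ref{l:double} gives a character $a$. Let $h$ represent the corestriction of $a\otimes X$ from $K$ to $F$. It is locally a coboundary at $\cT$, and
\[
h(\sigma)=\sum_{\gamma\in\Gal(K/F)}a(\gamma\sigma\gamma^{-1})\,\gamma^{-1}X\qquad(\sigma\in\Gamma_K).
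\]
Thus $h(\tau_u)=0$ and $h(\sigma_u)=c_u^\iota X$ for $u\in\cQ$. At each new ramified prime, $h\rho$ sends $(\sigma,\tau)$ to $(g,X)$. The image of $h\rho$ contains the submodule generated by $X$, and $h\rho$ agrees with $\rho$ modulo this submodule, so $h\rho$ is surjective. Such modifications can be iterated, the new primes being added either to $\cT$ or to $\cQ$.

First make modifications with $(c_u)=0$, adding the new primes to $\cQ$ with $Y_u=0$, until \eqref{e:pres} is surjective. Tensoring with $M$ and taking coinvariants then gives an exact sequence
\[
(R\otimes M)_H\longrightarrow M^{\cQ}\longrightarrow(M\otimes M)_H\longrightarrow0,
\]
with maps $(c_u)\otimes X\mapsto(c_u^\iota X)$ and $(Y_u)\mapsto\sum X_u\otimes Y_u$. So $(-Y_u)$ is a finite sum of tuples $(c_u^\iota X)$ with $(c_u)\in R$ and $X$ a second coordinate of $\cX$. Make the corresponding modifications in turn, now adding the new primes to $\cT$.
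\end{proof}

\subsection{Cocycles on congruence subgroups}\label{s:cong}

Let $G$ be a split connected reductive group over $\Z_p$ with derived group $G'$. Let $\bT\subset B$ be a split maximal torus and a Borel subgroup, and let $\bT'$, $B'$ be their intersections with $G'$. Write $\fg$ and $\ft$ for the Lie algebras of $G'$ and $\bT'$, and $\det$ for the map $G\to G/G'$. We assume the following throughout.

\begin{assG}
The group $G'$ is almost simple, the simple roots are linearly independent in $X^*(\bT)\otimes\F_p$, and the simple coroots are linearly independent in $X_*(\bT)\otimes\F_p$.
\end{assG}

This holds for all $p$ if $G$ is $\gln$, $\mathrm{GSp}_{2n}$, $\mathrm G_2$, $\mathrm F_4$ or $\mathrm E_8$. The independence conditions hold whenever $p$ does not divide the determinant of the Cartan matrix. Choose root homomorphisms $u_\alpha$ and a Chevalley basis $X_\alpha,H_\alpha$, so that
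\begin{equation}\label{e:sl2}
\Ad(u_\alpha(x))X_{-\alpha}=X_{-\alpha}+xH_\alpha-x^2X_\alpha .
\end{equation}
By Assumption G, the $H_\alpha$ with $\alpha$ simple form a basis of $\ft$. So the $G'(\Z_p)$-conjugates of the root vectors span $\fg$. Also, there is a cocharacter $\nu$ of $\bT$ whose pairings with the simple roots all equal one integer prime to $p$. We fix such a $\nu$. Let $\bT_\alpha\subset\bT'$ be the subtorus generated by the cocharacters orthogonal to $\alpha$, let $\ft_\alpha$ be its Lie algebra, and let $\pi_\alpha:\fg\to\ft/\ft_\alpha\cong\Z_p$ be the projection killing the root spaces.

For a $p$-adic field $E$ with ring of integers $\co$ and uniformiser $\vpi$, normalise $\ord$ by $\ord(\vpi)=1$ and put
\[
e=\ord(p),\qquad\fg_r=\fg\otimes\co/\vpi^r,\qquad U_m=\ker\bigl(G'(\co)\to G'(\co/\vpi^m)\bigr).
\]
For $r\le m$ we identify $\fg_r$ with $U_m/U_{m+r}$, writing $X\mapsto1+\vpi^mX$. Let $\cI_m$ be the augmentation ideal of $\Z[U_m]$. Taking $x=\vpi^m$ and $x=\vpi^{m+1}$ in \eqref{e:sl2} shows that
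\begin{equation}\label{e:aug}
\vpi^{2m+1}\fg_\co\subset\cI_m\fg_\co\subset\vpi^m\fg_\co .
\end{equation}

Now fix a finite Galois extension $E_0/\Q_p$, and let $E=E_0(\zeta)$, where $\zeta$ is a root of unity of order $p^s$ and $s$ is large. In this subsection \emph{bounded} means bounded independently of $s$. For example, $\ord(\zeta^j-1)$ is bounded for each fixed $j\ne0$, whereas $e\to\infty$.

\begin{lem}\label{l:tate}
There is a $b\in1+\vpi\co$ such that $a=b^2$ generates $E$ over $\Q_p(\zeta)$ and $\ord(q'(a))$ is bounded, where $q\in\Z_p[\zeta][X]$ is the minimal polynomial of $a$.
\end{lem}

\begin{proof}
The different of $E/\Q_p(\zeta)$ has bounded order. This is due to Tate \cite[\S3]{Tat}, and we recall why. For $L/\Q_p$ finite Galois, the $p$-adic valuation of the different is $\int_{-1}^\infty(1-|\Gal(L/\Q_p)^x|^{-1})\,dx$. Choose a positive integer $x_0$ with $\Gal(E_0/\Q_p)^{x_0}=1$. The ramification groups of $E$ and $\Q_p(\zeta)$ are isomorphic for $x\ge x_0$, and both have order at least $p^{s-x_0}$ for $x\le x_0$. So the two integrals differ by $O(p^{-s})$, while $e=O(p^s)$.

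Write $\co=\Z_p[\zeta][y]$ and put $b=1+(\zeta-1)y$. For $1\neq\gamma\in\Gal(E/\Q_p(\zeta))$, the order of $b-\gamma b$ is bounded. The element $b+\gamma b$ is a unit if $p\ne2$. If $p=2$ it is congruent to $b-\gamma b$ modulo $2$, so it has the same order when $s$ is large. Finally $q'(a)=\prod_{\gamma\ne1}(b-\gamma b)(b+\gamma b)$, and the number of factors is bounded.
\end{proof}

Let $P=U_1\rtimes\Z/p^s$, where the generator $\theta$ of $\Z/p^s$ acts by conjugation by $\nu(\zeta)$. Through $\theta\mapsto\nu(\zeta)$, this group acts on $\fg_r$ and on $W=\Hom_\co(\fg_r,\co/\vpi^r)$.

\begin{prop}\label{p:rigid}
There is an integer $c\ge0$ such that the following holds for all large $s$ and all $r\le e$. If $\psi:P\to W$ is a cocycle and $\psi(\theta)$ vanishes on $\ft$, then $\vpi^c\psi$ is a coboundary.
\end{prop}

Some condition on $\psi$ is needed, because a derivation $\partial:\co\to\co/\vpi^r$ gives an adjoint cocycle $g\mapsto\partial(g)g^{-1}$. The condition at $\theta$ restricts $\partial\zeta$, and Lemma \ref{l:tate} then restricts $\partial$.

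\begin{proof}
We repeatedly multiply $\psi$ by a bounded power of $\vpi$ or subtract a coboundary, and we indicate this by ``we may assume''. Write $W=W_0\oplus\bigoplus_\beta W_\beta$ for the weight decomposition, and let $e_\alpha\in W_\alpha$ be dual to $X_{-\alpha}$.

\emph{Step 1.} On each $W_\beta$ the operator $\theta-1$ is a scalar of bounded order. So we may assume that $\psi(\theta)=0$. Let $T_P$ be the abelian group generated by $\theta$ and $\bT'(\co)\cap U_1$. For $t\in T_P$ we have $(\theta-1)\psi(t)=(t-1)\psi(\theta)=0$, so we may assume that $\psi(T_P)\subset W_0$. For a root $\alpha$ and $x\in\vpi\co$ put $f^\alpha(x)=\psi(u_\alpha(x))$. The identity $\psi(tut^{-1})=t\psi(u)+(1-tut^{-1})\psi(t)$ and \eqref{e:sl2} give
\begin{equation}\label{e:conj}
f^\alpha(\alpha(t)x)=tf^\alpha(x)+\alpha(t)\,x\,\psi(t)(H_\alpha)\,e_\alpha\qquad(t\in T_P).
\end{equation}

\emph{Step 2.} Fix $\alpha$ and let $f_\beta$ be the $W_\beta$-component of $f^\alpha$. If $\beta\ne0,\pm\alpha$, choose a cocharacter $\kappa$ of $\bT_\alpha$ not orthogonal to $\beta$. Taking $t=\kappa(\zeta)$ in \eqref{e:conj} shows that we may assume $f_\beta=0$.

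The function $f_{-\alpha}$ is additive, and $f_{-\alpha}(b^2x)=b^{-2}f_{-\alpha}(x)$ for all $b\in1+\vpi\co$, by \eqref{e:conj} with $t=\alpha^\vee(b)$. Put $y=\vpi^2$ and $z=\vpi^4$. Each of $1+y$, $1+z$, $1+y+z$ is congruent modulo $p$ to such a $b^2$, also when $p=2$. Since $pW=0$, additivity shows that $f_{-\alpha}$ is killed by
\[
\frac1{1+y}+\frac1{1+z}-1-\frac1{1+y+z}=\frac{-yz(2+y+z)}{(1+y)(1+z)(1+y+z)},
\]
which has order at most $8$. So we may assume $f_{-\alpha}=0$. Then $f_0$ is additive and $f_0((1+y)x)=f_0(x)$. Consequently, for every root $\alpha$, the restriction of $f^\alpha$ to $\vpi^3\co$ takes values in $W_\alpha$, and is therefore additive.

\emph{Step 3.} Let $\alpha$ be simple, and let $f$ be this restriction. Taking $t=\theta$ in \eqref{e:conj} shows that $f$ is $\Z_p[\zeta]$-linear. Take $t=\alpha^\vee(b)$, with $a=b^2$ and $q$ as in Lemma \ref{l:tate}. Then $f(ax)=af(x)+xw$ for a fixed $w\in W_\alpha$. By induction $f(a^jx)=a^jf(x)+ja^{j-1}xw$, and so
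\[
0=f(q(a)x)=q'(a)xw .
\]
We may therefore assume that $w=0$. Then $f$ is linear over $\Z_p[\zeta][a]$, a ring which contains $q'(a)\co$. Thus we may assume that $f^\alpha(x)=xw_\alpha$, with $w_\alpha\in W_\alpha$, for all $x$ in an ideal $J$ of bounded order. We shall shrink $J$ a bounded number of times.

The $H_\alpha$ with $\alpha$ simple are a basis of $\ft$. By subtracting the coboundary of an element of $W_0$ we can therefore make all these $w_\alpha$ zero, and this preserves the conclusions of Steps 1 and 2. By \eqref{e:conj} we may then assume that $\psi(T_P)=0$.

\emph{Step 4.} For $\alpha$ simple and $x,y\in J$, apply $\psi$ to
\[
u_\alpha(x)u_{-\alpha}(y)=u_{-\alpha}(y/d)\,\alpha^\vee(d)\,u_\alpha(x/d),\qquad d=1+xy.
\]
This gives $u_\alpha(x)f^{-\alpha}(y)\in W_{-\alpha}$, whence $x^2f^{-\alpha}(y)=0$. So we may assume that $f^{-\alpha}$ also vanishes on $J$.

Now let $\gamma$ be a positive root which is not simple, and suppose that $f^\beta$ vanishes on $J$ for all positive $\beta$ of smaller height. Choose $\alpha$ simple with $\gamma-\alpha$ a root, and let $\beta=\gamma-m\alpha$ be the first root of the $\alpha$-string through $\gamma$. In Chevalley's formula
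\[
[u_\alpha(x),u_\beta(y)]=\prod_{i,j>0}u_{i\alpha+j\beta}(C_{ij}x^iy^j)
\]
we have $C_{m1}=\pm1$, because $\beta-\alpha$ is not a root \cite[\S5.2]{Car}. For $x,y\in J$ the left side is killed by $\psi$. By Step 2 and the induction hypothesis, the $W_\gamma$-component of $\psi$ on the right side is $f^\gamma(\pm x^my)$. So $f^\gamma$ vanishes on $J^{m+1}$. Negative roots are treated in the same way.

It follows that $\psi$ vanishes on $U_m$ for a bounded $m$. Since $U_m$ is normal in $P$, the values of $\psi$ lie in $W^{U_m}$, which is killed by $\vpi^{2m+1}$ by \eqref{e:aug}.
\end{proof}

\subsection{Cocycles for families of local lifts}\label{s:local}

In this subsection $E$ is any $p$-adic field and $v$ is a place of $F$.

\begin{defn}
A \emph{family} is a homomorphism $\Lambda:\Gamma_v\to G(\co[[X_1,\dots,X_l]])$, with $l\ge0$, whose determinant takes values in $(G/G')(\co)$. Its \emph{members} are the specialisations $\Lambda(\xi)$ at points of the open unit polydisc, and its \emph{centre} is $\lambda=\Lambda(0)$. Let $\Gamma_v$ act on $\fg_\co$ through $\lambda$. Let $Z^\circ\subset Z^1(\Gamma_v,\fg_\co)$ be spanned by the coboundaries and the cocycles $(\partial\Lambda/\partial X_i)(0)\lambda^{-1}$, and let $Z$ be its saturation. The \emph{rank} of $\Lambda$ is the rank of $Z$. Its \emph{depth} is the least $b\ge0$ with $\vpi^bZ\subset Z^\circ$.
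\end{defn}

The rank does not change when $E$ is enlarged. The next lemma takes the place of \cite[Proposition 2.2]{FKP3}.

\begin{lem}\label{l:taylor}
Let $\Lambda$ have depth at most $b$, and let $r\geq1$ and $m\ge2b+r$. Let $g\in U_{b+r}$, $\xi\in(\vpi^{b+r}\co)^l$ and $z\in Z$. Then there are $g'\in gU_{m-b}$ and $\xi'\equiv\xi\pmod{\vpi^{m-b}}$ with
\[
g'\Lambda(\xi')g'^{-1}\equiv(1+\vpi^mz)\,g\Lambda(\xi)g^{-1}\pmod{\vpi^{m+r}}.
\]
\end{lem}

\begin{proof}
Write $\vpi^bz=\sum_iy_i(\partial\Lambda/\partial X_i)(0)\lambda^{-1}+Y-\Ad(\lambda)Y$. Take $\xi'=\xi+\vpi^{m-b}y$ and $g'\equiv g(1+\vpi^{m-b}Y)\pmod{\vpi^{2(m-b)}}$. In the Taylor expansion the terms of order at least two vanish, since $2(m-b)\ge m+r$. The linear terms may be evaluated at $g=1$, $\xi=0$, since $(m-b)+(b+r)=m+r$.
\end{proof}

At an infinite place we use constant families. These have rank $\dim\fg-\dim\fg_E^{\Gamma_v}$. At auxiliary primes $v\nmid p$ we use the following two kinds of lifts and their $G(\co)$-conjugates. An element of $\bT(\co)$ is \emph{regular} if no root takes the value $1$ on it.

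A lift is \emph{toral} if it takes values in $\bT(\co)$ and its image contains a regular element. Its unramified twists with values in $\bT'$ form a family of rank $\dim\fg$.

A lift $\lambda$ is of \emph{root type} if it is tame and, for some root $\alpha$,
\[
\lambda(\sigma_v)=t\in\bT(\co)\text{ is regular},\qquad\alpha(t)=\chi(\sigma_v),\qquad\lambda(\tau_v)=u_\alpha(x).
\]
This is Ramakrishna's local condition, as used in \cite{FKP1}. We call $\max_\beta\ord(\beta(t)-1)$ the \emph{defect}. Varying $x$, and multiplying $t$ by elements of the formal group of $\bT_\alpha$, gives a family centred at $\lambda$. If cocycles are recorded by their values on $(\sigma_v,\tau_v)$, then $Z^\circ$ is spanned by
\[
\ft_\alpha\times0,\qquad(0,X_\alpha),\qquad\bigl((\beta(t)-1)X_\beta,\ (\Ad u_\alpha(x)-1)X_\beta\bigr)\quad\text{for all roots }\beta .
\]
So the rank is $\dim\fg$. If the defect is at most $b$ and $\ord(x)>b$, then dividing the last generators by $\beta(t)-1$ gives a basis of $Z$, and the depth is at most $b$. If $x=0$, then
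\begin{equation}\label{e:root}
Z/\vpi^rZ=\{z\in Z^1(\Gamma_v,\fg_r):\pi_\alpha(z(\sigma_v))=0,\ z(\tau_v)\in\co X_\alpha\}.
\end{equation}

We now turn to the remaining finite places. Let $\mathfrak X$ be the rigid generic fibre of the universal lifting ring of a homomorphism $\Gamma_v\to G(k)$. Recall that for $v\mid p$ a $\gln$-valued representation is \emph{trianguline} if its $(\varphi,\Gamma)$-module is a successive extension of modules of rank one. These correspond to characters of $F_v^\times$, which form the parameter of the triangulation. By \emph{regular trianguline} we mean that the parameter is regular in the sense of \cite[\S2]{BHS}; for other groups we mean trianguline with very regular parameter, as in \cite{CMQ}. Both conditions are invariant under twisting by central characters. We use the following results.

\begin{enumerate}
\item[(a)] If $v\nmid p$, every irreducible component of $\mathfrak X$ has dimension $\dim G$ \cite[Theorem A]{BG}. For $G=\gln$ the lifting ring is flat of relative dimension $n^2$, so that lifts exist \cite[Theorem 2.5]{Sho}.
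\item[(b)] If $v\mid p$, let $U_{\mathrm{tri}}$ be the set of pairs consisting of a lift and a regular parameter of a triangulation of it, and let $X_{\mathrm{tri}}$ be its Zariski closure. Then $U_{\mathrm{tri}}$ is Zariski open in $X_{\mathrm{tri}}$, and is smooth of pure dimension $\dim G+[F_v:\Q_p]\dim B$ if non-empty. This is \cite[Th\'eor\`eme 2.6]{BHS} for $\gln$ and \cite[Theorem B]{CMQ} in general. For $\gln$, the set $U_{\mathrm{tri}}$ is non-empty as a consequence of \cite{EG}, and $U_{\mathrm{tri}}\to\mathfrak X$ is an immersion at every point \cite[Lemma 2.3]{FKP3}.
\item[(c)] If $v\mid p$ and $G=\gln$, there is a crystalline lift with regular Hodge--Tate weights \cite[Theorem 6.4.4]{EG}. The crystalline lifts with these weights form a smooth closed subspace of $\mathfrak X$ of dimension $n^2+[F_v:\Q_p]\,n(n-1)/2$ \cite[Theorem 3.3.8]{Kis}.
\end{enumerate}

For general $G$ the map $U_{\mathrm{tri}}\to\mathfrak X$ is still an immersion on a dense open set, because it has countable fibres and we are in characteristic zero. For the countability, compose with a faithful representation. By the Jordan--H\"older theorem for $(\varphi,\Gamma)$-modules with $t$ inverted, the characters in a parameter of a given representation are determined up to order and multiplication by algebraic characters.

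\begin{lem}\label{l:families}
Let $v$ be finite, let $\lambda:\Gamma_v\to G(\co)$ be a lift, and let $N\ge1$. In each case below there is, after enlarging $E$, a family with determinant $\det\lambda$ whose members are congruent to $\lambda$ modulo $p^N$ and which has the stated properties.
\begin{enumerate}
\item If $v\nmid p$, the rank is at least $\dim\fg$.
\item If $v\mid p$ and $\lambda$ comes from a point of $X_{\mathrm{tri}}$, the members are regular trianguline and the rank is at least $\dim\fg+[F_v:\Q_p]\dim B'$.
\item If $v\mid p$, $G=\gln$ and $\lambda$ is crystalline with regular weights, the same holds for the members, and the rank is at least $\dim\fg+[F_v:\Q_p]\,n(n-1)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the smooth locus of $\mathfrak X_{\mathrm{red}}$, the space $U_{\mathrm{tri}}$, or the crystalline locus, respectively. A Zariski open dense subspace meets every non-empty affinoid open. So for any $N'$ there is a point of $Y$ at which $Y\to\mathfrak X$ is an immersion and whose lift is congruent to $\lambda$ modulo $p^{N'}$. A small polydisc around this point gives a homomorphism $\Lambda_1:\Gamma_v\to G(\co[[X_1,\dots,X_l]])$, congruent to $\lambda$ modulo $p^{N'}$, whose $l=\dim Y$ partial derivatives at $0$ are linearly independent.

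Let $Z_G$ be the maximal central torus, which is isogenous to $G/G'$. For large $N'$, the logarithm and exponential give a character $\vartheta$ with values in $Z_G(\co[[X_1,\dots,X_l]])$, trivial modulo $p^N$, such that $\det\vartheta=\det\Lambda_1/\det\lambda$. Put $\Lambda=\vartheta^{-1}\Lambda_1$. Its derivatives are the projections of those of $\Lambda_1$ along $\Hom(\Gamma_v,\operatorname{Lie}Z_G\otimes E)$. This space has dimension $\dim Z_G$ if $v\nmid p$ and $(1+[F_v:\Q_p])\dim Z_G$ if $v\mid p$, which gives (1) and (2). In (3) the determinant is constant on inertia, so $\vartheta$ is unramified and at most one dimension is lost.
\end{proof}

\section{Trianguline lifting theorems}

\subsection{The local data and the choice of coefficients}\label{s:setup}

Let $E_0/\Q_p$ be a finite Galois extension with ring of integers $\co_0$ and residue field $k_0$. Let $\br:\Gamma_{F,\cS}\to G(k_0)$ be any homomorphism, and let $\mu:\Gamma_{F,\cS}\to(G/G')(\co_0)$ lift $\det\br$. Until the end of \S\ref{s:general} we assume the following.

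\begin{assL}
For each $v\in\cS$, finite or infinite, we are given a family $\Lambda_v$ over $\co_0$ with determinant $\mu|_{\Gamma_v}$ whose centre lifts $\br|_{\Gamma_v}$. The ranks $d_v$ of these families satisfy
\begin{equation}\label{e:dim}
\sum_{v\in\cS}(d_v-\dim\fg)\ge0 .
\end{equation}
\end{assL}

Let $c$ be given by Proposition \ref{p:rigid}, and put $r_0=c+4$ and $C=8r_0$. Fix $s$ so large that the proposition applies to $E=E_0(\zeta)$, that $\nu(\zeta)$ is regular, and that $p^s$ and the ramification index of $E/E_0$ are at least $C$. Let $k$ now denote the residue field of $E$. Then $\co/\vpi^C$ is a $k$-algebra, and $\co_0\to\co/\vpi^C$ factors through $k_0$. In particular, every lift defined over $\co_0$ becomes the constant deformation modulo $\vpi^C$.

Let $\Delta$ be the image of $\Gamma_F$ under $(\br,\mu,\chi)$, a compact $p$-adic Lie group. For each root $\alpha$, the map $(\alpha,\det)$ on $\bT$ is surjective on Lie algebras over $E_0$. So there are an open normal pro-$p$ subgroup $\Delta_1\subset\Delta$, on which $\br$ is trivial, and homomorphisms
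\[
t_\alpha:\Delta_1\to\ker\bigl(\bT(\co_0)\to\bT(k_0)\bigr),\qquad\alpha\circ t_\alpha=\chi,\quad\det\circ\,t_\alpha=\mu .
\]
If $\chi(\delta)$ has infinite order, we can multiply $t_\alpha(\delta)$ by a residually trivial element of $\bT_\alpha(\co_0)$ so that every root takes a value of infinite order on the product. Do this for one such $\delta$ and every $\alpha$, and then take $p$-th powers. We obtain $\delta_*=\delta^p$ and regular elements $t_\alpha^*$ with $\alpha(t_\alpha^*)=\chi(\delta_*)$ and $\det t_\alpha^*=\mu(\delta_*)$. Put $b_0=\max_{\alpha,\beta}\ord(\beta(t^*_\alpha)-1)$.

For $1\le N\le\infty$, with $\co/\vpi^\infty=\co$, define
\[
\cG_N=\bigl\{(g,\delta,j)\in G(\co/\vpi^N)\times\Delta\times\Z/p^s:\ g\text{ lifts }\br(\delta),\ \det g=\mu(\delta)\det\nu(\zeta)^j\bigr\}.
\]
Then $\cG_N=\cG_\infty/U_N$, and $\cG_\infty$ is an extension of $\Delta$ by the group $P$ of \S\ref{s:cong}. The element $g^*_\alpha=(t_\alpha^*,\delta_*,0)$ is the $p$-th power of an element acting trivially on $\fg_C$ and on $\mu_p$. If a Frobenius element $\sigma_u$ has image $\delta_u\in\Delta$ sufficiently close to $\delta_*$, then
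\begin{equation}\label{e:nearby}
\sigma_u\mapsto t_\alpha^*\,t_\alpha(\delta_u\delta_*^{-1}),\qquad\tau_u\mapsto u_\alpha(x)\qquad(x\in\vpi\co)
\end{equation}
is a lift of root type with determinant $\mu$ and defect at most $b_0$, whose value on $\sigma_u$ is as close to $t_\alpha^*$ as we wish.

A homomorphism from $\Gamma_F$ or $\Gamma_v$ to $\cG_N$, or to one of the similar groups in \S\ref{s:charp}, is always required to have the canonical map to $\Delta$ as its second component. Its third component is denoted by $\eta$. For finite $N$ we apply \S\ref{s:embed} to these groups after dividing by a small open normal subgroup $1\times\Delta'\times0$. The Frattini subgroup of a compact $p$-adic Lie group is open, so surjectivity can be tested on this quotient when $\Delta'$ is small. The only effect is that the $\Delta$-component of Frobenius at a new prime is prescribed modulo an arbitrarily small $\Delta'$, rather than exactly.

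\subsection{Deformations in characteristic $p$}\label{s:charp}

Consider functors $\cV$ from finite sets and partially defined maps to finite-dimensional $\F_p$-vector spaces, with $\cV(\emptyset)=0$. Say that $\cV$ has \emph{degree at most $d$} if every $\cV(I)$ is spanned by the images of the $\cV(I')$ with $I'\subset I$ and $|I'|\le d$. We use the following form of the shrinking lemma \cite[Proposition 2]{SW}; compare \cite[Proposition 6.2]{Luo}.

\begin{lem}\label{l:shrink}
Let $\cV$ have degree at most $d$. For every finite set $J$ there is a finite set $I$ such that each $z\in\cV(I)$ is killed by some surjective partial map $I\to J$.
\end{lem}

\begin{proof}
Take $I=J\times\{1,\dots,l\}$. For $y\in\F_p^l$ let $f_y$ be the projection to $J$, restricted to the pairs $(j,i)$ with $y_i\ne0$. The map $y\mapsto f_y(z)\in\cV(J)$ is a sum of functions each depending on at most $d$ coordinates. It is thus polynomial of degree at most $d(p-1)$, and it vanishes at $0$. If $l>d(p-1)\dim\cV(J)$, it has another zero by the Chevalley--Warning theorem.
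\end{proof}

For a finite set $I$ and $m\ge1$ let $A_{I,m}=k[x_i,y_i:i\in I]/\fm^m$, where $\fm$ is generated by the variables. For $j\in(\Z/p^s)^I$ and $m\le C$ put $\nu_j=\prod_i\nu(1+y_i)^{j_i}$, which makes sense because $p^s\ge C$. Define
\begin{multline*}
\cG_{I,m}=\bigl\{(g,\delta,j)\in G(A_{I,m})\times\Delta\times(\Z/p^s)^I:\\
g\text{ lifts }\br(\delta),\ \det g=\det(\br(\delta)\nu_j)\bigr\}.
\end{multline*}
A partial map $I\to J$ induces $\cG_{I,m}\to\cG_{J,m}$: the variables and basis vectors indexed by $i$ go to those indexed by the image of $i$, or to zero if there is none. Surjective maps induce surjections. Write $U$ for the kernel of $G'(A_{I,m})\to G'(k)$.

Call a surjection $\rho:\Gamma_F\to\cG_{I,m}$ \emph{special} if there is a finite set of primes $\cR$, disjoint from $\cS$, such that:
\begin{enumerate}
\item[(i)] For $v\in\cS$, the map $\eta$ is trivial on $\Gamma_v$ and the first component of $\rho|_{\Gamma_v}$ is $U$-conjugate to $\br|_{\Gamma_v}$.
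\item[(ii)] For $v\in\cR$, the group $\Gamma_v$ maps into $\Delta_1$ and the first component of $\rho|_{\Gamma_v}$ is $U$-conjugate to $\nu_\eta$. The $\eta(\tau_v)$ with $v\in\cR$ generate $(\Z/p^s)^I$.
\item[(iii)] At every other ramified prime $u$, $\rho$ is tame, $\rho(\sigma_u)\in1\times\Delta_1\times0$, and $\rho(\tau_u)=(hu_\alpha(x)h^{-1},1,0)$ for some root $\alpha$, $x\in\fm$ and $h\in G'(A_{I,m})$.
\end{enumerate}
Surjective partial maps take special surjections to special surjections.

\begin{prop}\label{p:charp}
For every $I$ and every $m\le C$ there is a special surjection $\Gamma_F\to\cG_{I,m}$.
\end{prop}

\begin{proof}
We use induction on $m$, for all $I$ at once. We have $\cG_{I,1}=\Delta\times(\Z/p^s)^I$. Choose distinct primes $v_i\notin\cS$ which split in $F(\mu_{p^s})$, have Frobenius in $\Delta_1$, and at which all classes in $H^1(\Gamma_{F,\cS},\mu_{p^s})$ are trivial. By Poitou--Tate duality there are characters $\eta_i:\Gamma_F\to\Z/p^s$, trivial at $\cS$ and ramified only at $v_i$, with $\eta_i(\tau_{v_i})=1$. This settles the case $m=1$.

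Let $1\le m<C$. The kernel of $\cG_{I,m+1}\to\cG_{I,m}$ is $M_I=\fg\otimes\fm^m/\fm^{m+1}$. Put
\[
\cV_1(I)=\Hom\bigl(H^1(\cG_{I,m},M_I^*),\Q/\Z\bigr)=H_1(\cG_{I,m},M_I(-1)),\qquad\cV_2(I)=M_I\otimes_{\F_p}M_I .
\]
Both functors have degree at most $2m$. This is clear for $\cV_2$. For $\cV_1$, write $\cG_{I,m}=P_I\rtimes\Delta$, using the section $\delta\mapsto(\br(\delta),\delta,0)$. As $P_I$ acts trivially on $M_I(-1)$, the space $\cV_1(I)$ is spanned by the images of $P_I^{\mathrm{ab}}\otimes M_I(-1)$ and of $H_1(\Delta,\fg_k(-1))\otimes_k\fm^m/\fm^{m+1}$. The $\fm$-adic filtration shows that $P_I$ is generated by the $P_{I'}$ with $|I'|\le m$, and the bound follows.

Given $J$, choose $I_2$ by Lemma \ref{l:shrink} for $(\cV_2,J)$, and then $I_1$ for $(\cV_1,I_2)$. Take a special surjection onto $\cG_{I_1,m}$, and let $\cT$ consist of $\cS$, $\cR$ and its ramified primes. At each $v\in\cT$ it has a lift to $\cG_{I_1,m+1}$ of the same shape (i), (ii) or (iii). In case (iii) this uses that $u_\alpha(x)^p=1$ and $\bar\chi(\sigma_u)=1$. The obstruction defines an element of $\cV_1(I_1)$, which we kill by pushing everything forward along a surjective partial map $I_1\to I_2$.

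The pairs $(1,hu_\alpha(x)h^{-1})$ with $h\in G'(\Z_p)$ and $x\in\fm^m$ form an ample set. Proposition \ref{p:first} gives a surjection onto $\cG_{I_2,m+1}$ and an element $\sum X_u\otimes Y_u$ of $\cV_2(I_2)$. Kill this element by pushing forward along a surjective partial map $I_2\to J$. Proposition \ref{p:second} now gives a special surjection onto $\cG_{J,m+1}$.
\end{proof}

\subsection{Passage to characteristic zero}\label{s:infinite}

To gain one power of $\vpi$ we allow ourselves to alter the preceding $r-1$ powers, as in \cite[\S6]{FKP1}. We use this in the form given in \cite[Lemma 2.2]{Luo}.

\begin{lem}\label{l:digits}
Let $N\ge2r$, let $\rho_N:\Gamma_{F,\cT}\to\cG_N$ be a homomorphism, and let $\lambda_v:\Gamma_v\to\cG_\infty$ lift $\rho_N|_{\Gamma_v}$ for $v\in\cT$. Consider the problem of lifting the reduction of $\rho_N$ from $\cG_{N+1-r}$ to $\cG_{N+1}$, with the local lifts given by the $\lambda_v$. Its obstruction vanishes on every $\psi\in H^1(\Gamma_{F,\cT},\fg_r^*)$ with $\vpi^{r-1}\psi=0$.
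\end{lem}

\begin{proof}
Let $o'$ be the obstruction to lifting $\rho_N$ to $\cG_{N+r}$. The reduction map $\cG_{N+r}\to\cG_{N+1}$ induces multiplication by $\vpi^{r-1}$ between the kernels $\fg_r$ of the two problems. By functoriality $o(\psi)=o'(\vpi^{r-1}\psi)$.
\end{proof}

\begin{prop}\label{p:infinite}
There are a finite set of primes $\cR$ and a surjection $\rho_\infty:\Gamma_F\to\cG_\infty$ such that $\eta$ is trivial at $\cS$ and unramified outside $\cR$, and the first component of $\rho_\infty$ is
\begin{enumerate}
\item $U_1$-conjugate to the centre of $\Lambda_v$ at each $v\in\cS$;
\item toral at each $v\in\cR$;
\item of root type at every other ramified prime, with defect at most $b_0$ at all but finitely many of them.
\end{enumerate}
\end{prop}

\begin{proof}
For $N\ge C$ we construct surjections $\rho_N:\Gamma_{F,\cT_N}\to\cG_N$, together with lifts $\lambda_v:\Gamma_v\to\cG_\infty$ of $\rho_N|_{\Gamma_v}$, for $v\in\cT_N$, of the kinds listed.

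For $N=C$, apply Proposition \ref{p:charp} with $|I|=1$ and $m=C$. Compose with the surjection onto $\cG_C$ given by $x\mapsto\vpi$, $y\mapsto\zeta-1$. At $v\in\cS$, a conjugate of the centre of $\Lambda_v$ is a lift, by the choice of $s$. At $v\in\cR$, take a conjugate of $\nu(\zeta)^\eta t_\alpha$, for any $\alpha$, twisted by an unramified homomorphism to $\bT'(\co)\cap U_C$ chosen to make it toral. At a prime $u$ as in (iii), multiply $t_\alpha(\sigma_u)$ by an element of $\bT_\alpha(\co)\cap U_C$ to make it regular, and lift $x$ and $h$. This gives a lift of root type.

By (ii), there is a $v_0\in\cR$ such that $\eta(\tau_{v_0})$ generates $\Z/p^s$. Up to $U_1$-conjugacy, which we suppress from the notation, $\lambda_{v_0}$ has first component in $\bT(\co)$ and maps some element of inertia to $\theta\in P$. Hence it stays toral under all unramified twists with values in $\bT'$.

Suppose that $\rho_N$ has been constructed, and put $r=r_0$. In $\cG_{N+1}$ consider
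\[
M=U_{N+1-r}/U_{N+1}\cong\fg_r\quad\subset\quad M'=U_{N+1-4r}/U_{N+1}\cong\fg_{4r}.
\]
Both are killed by $p$. Let $o$ be the obstruction of Lemma \ref{l:digits}. Suppose that the class $\psi\in H^1(\cG_{N+1-r},M^*)$ is orthogonal at $v_0$ to all unramified homomorphisms $\Gamma_{v_0}\to\ft\otimes\co/\vpi^r$. By local duality, its values on inertia at $v_0$ vanish on $\ft\otimes\co/\vpi^r$. Inflate $\psi$ to $\cG_\infty$. As a $P$-module $M^*$ is isomorphic to $W$, so Proposition \ref{p:rigid} shows that $\vpi^c\psi$ is trivial on $P$. Thus $\vpi^c\psi$ comes from $H^1(\Delta,(M^*)^P)$, which is killed by $\vpi^3$ by \eqref{e:aug}. So $\vpi^{r-1}\psi=0$, and $o(\psi)=0$ by Lemma \ref{l:digits}.

It follows that we can make $o$ vanish on all of $H^1(\cG_{N+1-r},M^*)$ by twisting $\lambda_{v_0}$ by an unramified homomorphism to $\bT'(\co)\cap U_{N+1-r}$. Consider the pairs
\[
\bigl((ht_\alpha^*h^{-1},\delta_*,0),\ hu_\alpha(x)h^{-1}\bigr),\qquad\alpha\text{ a root},\ h\in G'(\Z_p).
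\]
They form an ample set for $M$ when $x$ runs over $\vpi^{N+1-r}\co$, and an ample set for $M'$ when $x$ runs over $\vpi^{N+1-4r}\co$. Proposition \ref{p:first}, applied to $M$, gives a surjection onto $\cG_{N+1}$ and elements $X_u,Y_u\in M$.

By \eqref{e:aug} we have $\cI_1^rM=0$ and $M=\vpi^{3r}M'\subset\cI_1^rM'$. In the coinvariants, an element of $\cI_1^r$ can be moved from one tensor factor to the other, where it acts through $\iota$. Hence the map $M\otimes_{\F_p}M\to(M'\otimes_{\F_p}M')_{U_1}$ is zero. So Proposition \ref{p:second} applies to $M'$ and removes the errors $Y_u$. Call the result $\rho_{N+1}$. At the places of $\cT_N$ it is the reduction of a $U_{N+1-4r}$-conjugate of $\lambda_v$, which becomes the new $\lambda_v$. At the new primes it is the reduction of a conjugate of a lift \eqref{e:nearby}.

Since $\rho_{N+1}\equiv\rho_N\pmod{\vpi^{N+1-4r}}$, the $\rho_N$ converge to a surjection $\rho_\infty$. At each place the successive conjugating elements converge, and so do the twists at $v_0$. This gives (1)--(3).
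\end{proof}

\subsection{Selmer groups and the general lifting theorem}\label{s:general}

Fix $\rho_\infty$ as above, and let $\Gamma_F$ act on $\fg_j$ through it. From now on constants may depend on $E$. Write $\ell$ for length over $\co$, and $|x|=\ell(\co x)$ for an element $x$ of an $\co$-module.

The representation of $U_1$ on $\fg_E$ is irreducible and non-trivial. By Lazard's comparison with Lie algebra cohomology \cite[V.2.4.10]{Laz} and Whitehead's lemmas, $H^i(U_1,\fg_E)=0$ for $i\le2$. So the finitely generated modules $H^i(U_1,\fg_\co)$, $i\le2$, are finite, and the same holds for the dual lattice. By inflation and restriction there is an $h_0$ such that, for all $j$ and for $M=\fg_j$ or $\fg_j^*$,
\begin{equation}\label{e:lazard}
\ell(H^0(\Gamma_F,M))\le h_0,\qquad\vpi^{h_0}H^1(\cG_\infty,M)=0 .
\end{equation}
Fix a root $\alpha$, and let $\pi_\alpha^*:\fg_r^*\to((\co/\vpi^r)X_\alpha)^*$ be restriction.

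\begin{lem}\label{l:detect}
There is a $c_1\geq1$ such that, for all $r$ and all cocycles $\phi\in Z^1(\Gamma_F,\fg_r)$ and $\psi\in Z^1(\Gamma_F,\fg_r^*)$, some $\gamma\in\Gamma_F$ satisfies
\[
\rho_\infty(\gamma)=g_\alpha^*,\qquad|\pi_\alpha\phi(\gamma)|\ge|[\phi]|-c_1,\qquad|\pi_\alpha^*\psi(\gamma)|\ge|[\psi]|-c_1 .
\]
\end{lem}

\begin{proof}
Let $H=\ker\rho_\infty$. The group $\phi(H)$ is stable under $U_1$, and by \eqref{e:lazard} it contains an element $x$ with $|x|\ge|[\phi]|-h_0$. By irreducibility, the $\co$-span of the $U_1$-translates of $\pi_\alpha$ has finite index in the dual of $\fg_\co$. So there is an $h\in H$ with $|\pi_\alpha\phi(h)|\ge|[\phi]|-c_2$, for a constant $c_2$. The same holds for $\psi$, using the translates of $X_\alpha$.

Put $c_1=c_2+e$, and choose $\gamma_0$ above $g_\alpha^*$. We have $\phi(h\gamma_0)=\phi(h)+\phi(\gamma_0)$ for $h\in H$. So the set of $h$ for which the first inequality fails at $h\gamma_0$ is empty or a coset of a subgroup of $H$. By the choice of $c_1$ this subgroup has index at least $p^2$. The same is true for the second inequality, and two such cosets cannot cover $H$.
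\end{proof}

\begin{thm}\label{t:general}
Under Assumptions G and L, $\br$ has a finitely ramified lift $\rho:\Gamma_F\to G(\co)$ such that:
\begin{enumerate}
\item the image of $\rho$ contains $U_1$;
\item for each $v\in\cS$, $\rho|_{\Gamma_v}$ is $U_1$-conjugate to a member of $\Lambda_v$;
\item $\mu^{-1}\det\rho$ has finite $p$-power order and is trivial on $\Gamma_v$ for $v\in\cS$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $r>4h_0+2c_1$. Conjugate the $\Lambda_v$, $v\in\cS$, so that they are centred at $\rho_\infty|_{\Gamma_v}$. At $\cR$ and at the other ramified primes of $\rho_\infty$ take the families of \S\ref{s:local} with these centres. Only finitely many primes ramify modulo $\vpi^{b_0+1}$, so the depths of all these families are bounded by some $b\ge b_0$. Fix $N\ge2b+2r$ so large that $U_{N-r}$ lies in the Frattini subgroup of $\cG_\infty$.

By a \emph{datum} we mean a finite set $\cT\supset\cS\cup\cR$, outside which $\rho_\infty\bmod\vpi^N$ is unramified, together with a family $\Lambda_v$ for each $v\in\cT$. These families must have depth at most $b$, determinant $\det\rho_\infty$, and centre congruent to $\rho_\infty|_{\Gamma_v}$ modulo $\vpi^N$. They must be the given ones at $\cS$, and have rank $\dim\fg$ elsewhere. We have just seen that a datum exists.

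\emph{Step 1: comparison of Selmer groups.} Given a datum and $j\le r$, let $Z_v$ be the module of cocycles attached to $\Lambda_v$. Since $Z_v$ is saturated, $Z_v/\vpi^j$ embeds in $Z^1(\Gamma_v,\fg_j)$. It contains the coboundaries. Let $L_{v,j}$ be its image in $H^1(\Gamma_v,\fg_j)$. Let $\Sel_j\subset H^1(\Gamma_{F,\cT},\fg_j)$ and $\Sel_j^*\subset H^1(\Gamma_{F,\cT},\fg_j^*)$ be defined by the $L_{v,j}$ and by their annihilators. We have
\[
\ell(L_{v,j})=j(\operatorname{rank}\Lambda_v-\dim\fg)+\ell(H^0(\Gamma_v,\fg_j)).
\]
If $d\geq0$ is the sum in \eqref{e:dim}, the Greenberg--Wiles formula \cite[8.7.9]{NSW} and \eqref{e:lazard} show that $\ell(\Sel_j)-\ell(\Sel_j^*)$ differs from $jd$ by at most $h_0$.

By \eqref{e:lazard}, the kernel and cokernel of $H^1(\Gamma_{F,\cT},\fg_j)\to H^1(\Gamma_{F,\cT},\fg_r)[\vpi^j]$ have length at most $h_0$. The inverse image of $\Sel_r$ under this map is $\Sel_j$, again because the $Z_v$ are saturated. So $\ell(\Sel_r[\vpi^j])$ differs from $\ell(\Sel_j)$ by at most $h_0$. The same holds for the dual Selmer groups, since $L_{v,r}$ surjects onto $L_{v,j}$. Combining these estimates gives
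\begin{equation}\label{e:compare}
\ell(\vpi^j\Sel_r)\ge\ell(\vpi^j\Sel_r^*)-4h_0 .
\end{equation}

\emph{Step 2: auxiliary primes.} Choose a datum for which $\ell(\Sel_r)$ is minimal. We claim that $\vpi^{r-1}\Sel_r^*=0$. If not, there is a class $[\psi]\in\Sel_r^*$ with $|[\psi]|=r$. Then \eqref{e:compare}, with $j=r-4h_0-1$, gives a class $[\phi]\in\Sel_r$ with $|[\phi]|\ge r-4h_0$. Take $\gamma$ from Lemma \ref{l:detect}. By Chebotarev's theorem there is a prime $u\notin\cT$ such that $\phi$, $\psi$, $\eta$ and the first component of $\rho_\infty\bmod\vpi^N$ take the same values on $\sigma_u$ as on $\gamma$, and such that the image of $\sigma_u$ in $\Delta$ is very close to $\delta_*$. Adding $u$, with the family centred at the lift \eqref{e:nearby} for $x=0$, gives a new datum. Let $\Sel_r'$ be its Selmer group.

By \eqref{e:root}, evaluation at $\tau_u$ maps $\Sel_r'$ to $(\co/\vpi^r)X_\alpha$. The kernel consists of the $\phi'\in\Sel_r$ with $\pi_\alpha\phi'(\sigma_u)=0$, so it has length at most $\ell(\Sel_r)-(r-4h_0-c_1)$. By the reciprocity law, every $\phi'\in\Sel_r'$ has $\langle\phi',\psi\rangle_u=0$. So the image is an $\co$-submodule killed by $\pi_\alpha^*\psi(\sigma_u)$, and has length at most $c_1$. Therefore
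\[
\ell(\Sel_r')\le\ell(\Sel_r)-r+4h_0+2c_1<\ell(\Sel_r).
\]
This contradiction proves the claim.

\emph{Step 3: lifting with $\cT$ fixed.} For $m\ge N$ we construct homomorphisms $\rho'_m:\Gamma_{F,\cT}\to\cG_m$, congruent to $\rho_\infty$ modulo $\vpi^{N-r}$, whose restriction to each $\Gamma_v$, $v\in\cT$, is the reduction of some $g_v\Lambda_v(\xi_v)g_v^{-1}$ with $g_v\in U_{b+r}$ and $\xi_v\equiv0\pmod{\vpi^{b+r}}$. We start from $\rho_\infty\bmod\vpi^N$.

Given $\rho'_m$, consider the problem of lifting its reduction from $\cG_{m+1-r}$ to $\cG_{m+1}$ with these local lifts. By Lemma \ref{l:digits} and Step 2, the obstruction vanishes on $\Sel_r^*$. On $H^1(\Gamma_{F,\cT},\fg_r^*)$ it therefore equals $-\sum_{v\in\cT}\langle z_v,\cdot\rangle_v$ for some $z_v\in Z_v$. By Lemma \ref{l:taylor} we can multiply the local lifts by $1+\vpi^{m+1-r}z_v$ modulo $\vpi^{m+1}$, without changing $g_v$ and $\xi_v$ modulo $\vpi^{m+1-r-b}$. Lemma \ref{l:obs} then gives $\rho'_{m+1}$, after a further adjustment of the $g_v$ by elements of $U_{m+1-r}$.

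The $\rho'_m$, the $g_v$ and the $\xi_v$ converge. The limit $\Gamma_{F,\cT}\to\cG_\infty$ agrees with $\rho_\infty$ modulo $U_{N-r}$, so it is surjective. Its first component is the required lift.
\end{proof}

\subsection{Trianguline lifts for $\gln$}

For each real place $v$, choose a lift of $\br|_{\Gamma_v}$ to characteristic zero, and let $a_v\in\Z$ be the trace of complex conjugation in this lift. For $p\ne2$ such a lift exists, and $a_v$ is the difference of multiplicities used in the introduction. For $p=2$, an element of order at most $2$ in $\gln(k)$ is conjugate to a block sum of matrices $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $(1)$. Lifting the blocks $(1)$ alternately to $1$ and $-1$, we can always arrange that $|a_v|\le1$. Theorem \ref{t:main} is thus contained in the case $\Sigma=\emptyset$ of the following result.

\begin{thm}\label{t:gln}
Let $F$ be any number field, $k$ a finite field of any characteristic $p$, and $\br:\Gamma_F\to\gln(k)$ any representation, with $n\geq 2$. Let the $a_v$ be as above, and let $\Sigma$ be a set of places above $p$ such that
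\begin{equation}\label{e:budget}
\sum_{v\ \mathrm{real}}a_v^2+2(n-1)\sum_{v\in\Sigma}[F_v:\Q_p]\le nr_1+2(n-1)r_2 .
\end{equation}
Then $\br$ has a finitely ramified lift $\rho:\Gamma_F\to\gln(\co)$, for the ring of integers $\co$ of some finite extension of $W(k)[1/p]$, such that:
\begin{enumerate}
\item $\rho$ is regular trianguline at each place above $p$ outside $\Sigma$;
\item at each $v\in\Sigma$, a twist of $\rho|_{\Gamma_v}$ by a residually trivial character is crystalline with regular Hodge--Tate weights;
\item complex conjugation at each real place $v$ has trace $a_v$;
\item the image of $\rho$ contains the kernel of $\mathrm{SL}_n(\co)\to\mathrm{SL}_n(\co/\vpi)$.
\end{enumerate}
\end{thm}

\begin{proof}
We verify Assumption L for a sufficiently large $E_0$. Let $\cS_0$ consist of the places above $p$ and $\infty$ and those at which $\br$ ramifies. At the infinite places take the constant families given by the chosen lifts. At the finite places of $\cS_0$, the results (a)--(c) of \S\ref{s:local} provide lifts to which Lemma \ref{l:families} applies. We use case (3) of that lemma at $\Sigma$, and case (2) at the other places above $p$.

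These families must be given a common global determinant. Let $\mu_0$ be the Teichm\"uller lift of $\det\br$, and put $\epsilon_v=\mu_0^{-1}\det\Lambda_v$. This character is residually trivial, so it factors through a finitely generated $\Z_p$-module. It is therefore the product of a character of $p$-power order and the $n$-th power of a residually trivial character. After twisting the $\Lambda_v$ at the finite places, we may assume that every $\epsilon_v$ has $p$-power order. By the Grunwald--Wang theorem \cite[Chapter X, Theorem 5]{AT} there is a character $\epsilon$ of $\Gamma_F$ of finite order with components $\epsilon_v$ at $\cS_0$. Replace $\epsilon$ by its $p$-primary part and put $\mu=\mu_0\epsilon$.

Let $\cS$ consist of $\cS_0$ and the primes at which $\epsilon$ ramifies. For $v\in\cS\smallsetminus\cS_0$ we need a lift with determinant $\mu$. In a suitable basis $\br(\sigma_v)$ is upper triangular. Lift it to an upper triangular matrix $A$ over $\overline\Z_p$, with diagonal entries $x_1,\dots,x_n$. By perturbing $x_1$ we can make the valuations of all the $x_1-x_i$, $i>1$, as small as we like. By scaling we can also arrange that $\det A=\mu_0(\sigma_v)$. Then $\Pi=\prod_{i>1}(A-x_i)/(x_1-x_i)$ is an idempotent of rank one commuting with $A$, and $(\epsilon(\gamma)-1)\Pi$ has entries in the maximal ideal for every $\gamma$. The product of $1+(\epsilon-1)\Pi$ with the unramified representation $\sigma_v\mapsto A$ is the required lift. Apply Lemma \ref{l:families}(1) to it.

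For $\gln$ we have $\dim B'=n(n+1)/2-1$, which exceeds $n(n-1)/2$ by $n-1$. So the sum in \eqref{e:dim} is at least
\begin{multline*}
(r_1+2r_2)\Bigl(\frac{n(n+1)}2-1\Bigr)-(n-1)\sum_{v\in\Sigma}[F_v:\Q_p]\\
-\sum_{v\ \mathrm{real}}\Bigl(\frac{n^2+a_v^2}2-1\Bigr)-r_2(n^2-1).
\end{multline*}
Twice this number is the right side of \eqref{e:budget} minus the left side. Hence Assumption L holds, and Theorem \ref{t:general} gives $\rho$.
\end{proof}

\begin{cor}\label{c:cm}
Let $F$ be a CM field with complex conjugation $c$, and suppose that the set of places above $p$ is a disjoint union $\Sigma\sqcup\Sigma^c$. Then every $\br:\Gamma_F\to\gln(k)$ has an absolutely irreducible, finitely ramified lift which is crystalline with regular Hodge--Tate weights at $\Sigma$ and regular trianguline at $\Sigma^c$.
\end{cor}

\begin{proof}
Here \eqref{e:budget} is an equality. Let $\rho$ be given by Theorem \ref{t:gln}, and view the twisting characters $\vartheta_v$ in (2) as characters of $F_v^\times$. Consider the character $x\mapsto\prod_{v\in\Sigma}\vartheta_v((x/x^c)_v)$ of $(\co_F\otimes\Z_p)^\times$. Let $l\ne p$ be an odd prime. If $x$ is a global unit congruent to $1$ modulo $l$, then $x/x^c$ is a root of unity congruent to $1$ modulo $l$, so it is $1$. Our character therefore descends to an open subgroup of the ray class group of conductor $lp^\infty$. It extends to a residually trivial character $\vartheta$ of the whole group, and $\rho\otimes\vartheta$ has the stated properties.
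\end{proof}

\begin{rem}
When \eqref{e:weak} fails, as it does for an even two-dimensional representation of $\Gamma_\Q$ with $p\neq2$, the expected dimension is negative. Trianguline lifts can still exist, for instance lifts with finite image. We neither prove nor disprove their existence in general in that range.
\end{rem}

\subsection{Trianguline lifts for other reductive groups}

\begin{thm}\label{t:G}
Let $G$ satisfy Assumption G, let $\br:\Gamma_{F,\cS}\to G(k_0)$ be any homomorphism, and let $\mu$ lift $\det\br$ as in \S\ref{s:setup}. For each $v\in\cS$ let $\lambda_v:\Gamma_v\to G(\co_0)$ be a lift of $\br|_{\Gamma_v}$ with determinant $\mu$, coming from a point of $X_{\mathrm{tri}}$ if $v\mid p$. Assume that
\[
\sum_{v\mid\infty}\dim\fg_{E_0}^{\lambda_v(\Gamma_v)}\le[F:\Q]\dim B' .
\]
Then for every $N\geq1$ there are a finite extension $\co$ of $\co_0$ and a finitely ramified lift $\rho:\Gamma_F\to G(\co)$ of $\br$ which is regular trianguline above $p$ and whose image contains $U_1$. For $v\in\cS$, a $U_1$-conjugate of $\rho|_{\Gamma_v}$ is congruent to $\lambda_v$ modulo $p^N$. The character $\mu^{-1}\det\rho$ has finite order, and it can be taken to be trivial if the isogeny $Z_G\to G/G'$ has degree prime to $p$.
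\end{thm}

\begin{proof}
Take the constant families at the infinite places and those of Lemma \ref{l:families}(1) and (2) at the finite places of $\cS$. The displayed inequality gives \eqref{e:dim}, so Theorem \ref{t:general} applies. For the last assertion, $\mu^{-1}\det\rho=\det\nu(\zeta)^\eta$ lifts uniquely to a character of $p$-power order with values in $Z_G(\co)$, and we twist by its inverse. This changes nothing at $\cS$. The image still contains $U_1$, because the homomorphism to $\cG_\infty$ constructed in the proof of Theorem \ref{t:general} is surjective.
\end{proof}

\end{document}
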